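\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[unicode]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\zero}{\mathbf{0}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Lat}{Lat}
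\DeclareMathOperator{\Span}{span}
\DeclareMathOperator{\dist}{dist}

\title{The invariant subspace lattice problem for compact lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $L$ be a complete lattice with at least two elements which carries a
compact metrizable topology with closed order. We construct a quasinilpotent
operator on the separable Hilbert space whose lattice of invariant subspaces is
isomorphic to $L$. This describes all invariant subspace lattices that are
compact in the strong operator topology. In particular, every finite lattice
occurs, and a chain occurs exactly when it is isomorphic to a closed subset of
$[0,1]$. The construction builds on the recent counterexample to the invariant
subspace problem for Hilbert space.
\end{abstract}

\textit{Attainable lattices} $\cdot$
\textit{Invariant subspaces} $\cdot$
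\textit{Unicellular operators}

\section{Introduction}
Let $T$ be a continuous linear operator on a locally convex space $X$.
The closed subspaces $M$ with $T(M)\subset M$, ordered by inclusion, form a
complete lattice $\Lat T$. The invariant subspace lattice problem asks which
lattices arise in this way. When $X$ is a separable Hilbert space they are
called attainable (see \cite{Ros} and \cite[Chapter 4]{RR}). The invariant
subspace problem is the smallest instance of this question: it asks whether the
two-element chain occurs on an infinite dimensional space.

P. Enflo \cite{Enflo} and C. Read \cite{Read} showed that this chain occurs on
Banach spaces. A. Atzmon \cite{Atzmon} obtained it on a nuclear Fréchet space,
M. Goliński \cite{Gol} on several classical Fréchet spaces with a continuous
norm, and M. Goliński and A. Przestacki \cite{GP} on $C^\infty(\R)$ (see also the
later paper of Q. Menet \cite{Menet}).

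The Hilbert space case, which is recalled in \cite{GP} as a central open
problem, was settled in December 2026 in a preprint by Claude (Anthropic)
\cite{Claude}. An account of that construction was given by C. Badea
\cite{Badea}, who also found a quasinilpotent Hilbert space operator with
exactly four invariant subspaces. D. Mathur and D. Gupta \cite{MG} carried the
construction over to $L^p$.

On a finite dimensional complex space the finite attainable lattices are just
the products of chains, as shown by L. Brickman and P. Fillmore \cite{BF}.
In infinite dimensions much of the work has concerned chains. The Volterra
operator gives $[0,1]$ and suitable weighted shifts give well-ordered chains or
their duals (see W. Donoghue \cite{Don}). Further chains were obtained by
P. Rosenthal \cite{Ros}, Y. Domar \cite{Domar}, and J. Barría and K. Davidson
\cite{BD}. As far as we know, neither the finite attainable lattices nor the
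attainable chains have been described.

In this paper we solve the problem for compact lattices. We show that every
complete lattice with at least two elements which carries a compact metrizable
topology with closed order is isomorphic and homeomorphic to $\Lat T$, for a
quasinilpotent operator $T$ on the real or complex separable Hilbert space.
Conversely, every $\Lat T$ which is compact in the strong operator topology is
of this kind. In particular:
\begin{itemize}
  \item Every finite lattice with at least two elements is attainable, for
        instance the pentagon or the lattice of the Fano plane.
  \item A chain with at least two elements is attainable if and only if it is
        isomorphic to a closed subset of $[0,1]$.
  \item The subgroup lattice of any non-trivial countable group and the lattice
        of closed subsets of any non-empty compact metric space are attainable.
\end{itemize}
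The two-element case is the theorem of \cite{Claude}. Lattices which admit no
such topology are not treated here.

The frame of the proof comes from \cite{Claude}, as presented in
\cite[Section 2]{Badea}. There a nilpotent matrix is repeatedly replaced by a
small perturbation of a sum of its copies, on which polynomials act almost
independently. The copies are joined into one Jordan cell, and an estimate
obtained by compactness at one stage is carried to the limit by averaging over
the copies. The use of compactness at a finite stage goes back to Read
(cf.\ \cite[Section 3]{GP}). That scheme destroys all invariant subspaces, and
we have to destroy all except a prescribed family. The tools for this are
developed in Sections \ref{sec:split}--\ref{sec:round}. No result of
\cite{Claude} or \cite{Badea} is used without proof.

\section{Preliminaries}
The scalar field $\K$ is $\R$ or $\C$, the set $\N$ contains $0$, and
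$[m]=\{1,\dots,m\}$. Operators are bounded and linear, and increasing means
order preserving. We write $\oplus$ for orthogonal sums, $\dotplus$ for
algebraic direct sums and $P_M$ for the orthogonal projection onto $M$. The
topology of $\Lat T$ is the strong operator topology of these projections. The
compression of an operator $A$ to a subspace $H$ is $P_HA|_H$. A tuple
$\bx=(x_1,\dots,x_r)\in H^r$ is a vector of the orthogonal sum of $r$ copies of
$H$, on which operators act coordinatewise.

\subsection{Compact lattices}
\begin{definition}
A compact lattice is a complete lattice $L$ with at least two elements, equipped
with a compact metrizable topology for which $\{(a,b):a\leq b\}$ is closed in
$L\times L$. Its least and greatest elements are denoted by $\zero$ and $\one$.
A coordinate on $L$ is a continuous increasing function
$\phi\colon L\to[0,1]$ with $\phi(\zero)=0$ and $\phi(\one)=1$.
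\end{definition}

\begin{remark}
The lattice operations need not be continuous. Apart from trivial cases,
examples are: finite lattices, closed subsets of $[0,1]$, the linear subspaces
of $\R^d$, the subgroups of a countable group $\Gamma$ (a closed subset of
$\{0,1\}^\Gamma$), and the closed subsets of a compact metric space (with the
Hausdorff metric, the empty set being isolated).
\end{remark}

From now on $L$ is a fixed compact lattice. We also fix a sequence as in the
next proposition.

\begin{proposition}
\label{prop:coordinates}
There is a sequence $(\phi_n)_{n\in\N}$ of coordinates, in which every term is
repeated infinitely often, such that for all $a\not\leq b$ we have
$\phi_n(a)>\phi_n(b)$ for some $n$.
\end{proposition}
\begin{proof}
By a theorem of Nachbin \cite[Chapter I]{Nachbin}, if $a\not\leq b$ in a compact
space with a closed order, then there is a continuous increasing function
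$\phi$ with values in $[0,1]$ such that $\phi(a)=1$ and $\phi(b)=0$. In our case
$\phi$ is a coordinate. So the open sets $\{(a,b):\phi(a)>\phi(b)\}$ cover the
second countable space $\{(a,b):a\not\leq b\}$, and countably many of them
suffice.
\end{proof}

\subsection{Nilpotent operators}
For an operator $T$ let $\A(T)=\{p(T):p\text{ is a polynomial},\ p(0)=0\}$ and
let $\A_1(T)$ be the unit ball of $\A(T)$. If $\B$ is a linear space of
operators on a finite dimensional Hilbert space $H$, then for $x,y\in H$ and
$\bx,\by\in H^r$ we put
\[
  g_\B(x,y)=\max\{|\langle Bx,y\rangle|:B\in\B,\ \|B\|\leq1\},
  \qquad
  G_\B(\bx,\by)=\sum_{j,l=1}^r g_\B(x_j,y_l).
\]
For $\B=\A(T)$ we write $g_T$ and $G_T$.

\begin{lemma}
\label{lem:nil}
Let $T$ be a nilpotent operator on a finite dimensional Hilbert space $H$ and
let $\eps>0$.
\begin{enumerate}[leftmargin=2\parindent]
\item There is a Hilbert norm $|\cdot|\leq\|\cdot\|$ on $H$ such that
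      $|Tx|\leq\eps|x|$ for all $x$.
\item There is $\eta>0$ with the following property. If $A\mapsto\widehat A$ is
      a contractive homomorphism of $\A(T)$ into the operators on a Hilbert
      space and $\|T'-\widehat T\|<\eta$, then for every $A\in\A_1(T)$ there is
      $A'\in\A_1(T')$ with $\|A'-\widehat A\|<\eps$.
\item If $K\in\Lat T$, then there is a nilpotent operator $T'$ on $H$ such that
      $\|T'-T\|<\eps$ and $\A(T')x\supset K$ for every $x\in H\setminus K$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1) take $|x|^2=c\sum_{j\geq0}\eps^{-2j}\|T^jx\|^2$ with a small $c>0$.

For (2) note that every $A\in\A_1(T)$ equals $p(T)$, where $p(0)=0$ and the
degree and the coefficients of $p$ are bounded in terms of $T$ only. If $\eta$
is small, then $\|p(T')-p(\widehat T)\|<\eps/2$ for all these $p$. We take
$A'=p(T')/\max\{1,\|p(T')\|\}$.

For (3) choose a basis $f_1,\dots,f_d$ of $H$ whose initial vectors span $K$ and
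for which $Tf_j\in\Span\{f_i:i<j\}$. Let $Uf_1=0$, $Uf_j=f_{j-1}$ for $j\geq2$,
and $T'=T+cU$. For all small $c>0$ the coefficient of $f_{j-1}$ in $T'f_j$ is
non-zero for each $j\geq2$. If the last non-zero coefficient of $x$ is that of
$f_j$, then $\A(T')x=\Span\{f_i:i<j\}$, and this contains $K$ when $x\notin K$.
\end{proof}

\section{The strategy}
Our operator will be a limit of nilpotent operators on an increasing sequence of
finite dimensional spaces. Each of them is related to the previous one in the
following way (cf.\ \cite[Definition 2.1]{Badea}).

\begin{definition}
\label{def:ext}
Let $T$ and $T'$ be nilpotent operators on finite dimensional Hilbert spaces $H$
and $H'$, and let $\gamma>0$. We call $T'$ a $\gamma$-extension of $T$ if
$H'=H^k\oplus F$ for some $k\geq1$ and:
\begin{enumerate}[leftmargin=2\parindent]
\item We have $\|T'-T\oplus\dots\oplus T\oplus0\|<\gamma$.
\item For all $A_1,\dots,A_k\in\A_1(T)$ there is $A'\in\A_1(T')$ with
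      $\|A'-A_1\oplus\dots\oplus A_k\oplus0\|<\gamma$.
\end{enumerate}
In this situation we regard $H$ as a subspace of $H'$ by means of the isometry
$x\mapsto k^{-1/2}(x,\dots,x,0)$.
\end{definition}

\begin{remark}
\label{rem:ext}
A $\gamma'$-extension of a $\gamma$-extension is a
$(\gamma+\gamma')$-extension, and the embeddings agree. By Lemma
\ref{lem:nil}(2), every nilpotent operator on $H\oplus F$ which is close enough
to $T\oplus0$ is a $\gamma$-extension of $T$ with $k=1$. How close it has to be
does not depend on $F$.
\end{remark}

The point of Definition \ref{def:ext} is that almost invariant configurations of
vectors can be pulled back from $H'$ to $H$, with a loss that does not depend on
$k$.

\begin{lemma}
\label{lem:average}
Let $T'$ be a $\gamma$-extension of $T$. Let $\bx,\by\in(H')^r$ have norm at most
$1$, and let $\bu,\bv\in H^r$ satisfy $\|\bx-\bu\|\leq\delta$ and
$\|\by-\bv\|\leq\delta$. Then there are $\bx',\by'\in H^r$ such that
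\[
  \|\bx'-\bu\|\leq2\delta,\qquad \|\by'-\bv\|\leq2\delta,\qquad
  G_T(\bx',\by')\leq3\left(G_{T'}(\bx,\by)+r\gamma\right).
\]
\end{lemma}
\begin{proof}
For $x=(h_1,\dots,h_k,f)\in H'$ put $x^{(s)}=\sqrt k\,h_s$. Then $x^{(s)}=x$ for
$x\in H$, and always $\frac1k\sum_s\|x^{(s)}\|^2\leq\|x\|^2$. Given $x,y\in H'$,
choose $A_s\in\A_1(T)$ with
$\langle A_sx^{(s)},y^{(s)}\rangle=g_T(x^{(s)},y^{(s)})$. Then
\[
  \frac1k\sum_{s=1}^k g_T(x^{(s)},y^{(s)})
  =\langle(A_1\oplus\dots\oplus A_k\oplus0)x,y\rangle
  \leq g_{T'}(x,y)+\gamma\|x\|\|y\|.
\]
Since $\sum_{j,l}\|x_j\|\|y_l\|\leq r$, the average of
$G_T(\bx^{(s)},\by^{(s)})$ over $s$ is at most $G_{T'}(\bx,\by)+r\gamma$. The
averages of $\|\bx^{(s)}-\bu\|^2$ and $\|\by^{(s)}-\bv\|^2$ are at most
$\delta^2$. So for $(\bx',\by')=(\bx^{(s)},\by^{(s)})$ the three required
inequalities fail for at most $k/4$, $k/4$ and $k/3$ values of $s$ respectively.
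Some $s$ remains.
\end{proof}

At each stage the lattice $L$ will be represented by finitely many invariant
subspaces.

\begin{definition}
A model consists of a nilpotent operator $T$ on a finite dimensional Hilbert
space $H$, a tuple $\rho=(\rho_1,\dots,\rho_m)$ of coordinates with $m\geq1$, and
an increasing family $(M_S)_{S\subset[m]}$ in $\Lat T$ with $M_\emptyset=0$ and
$M_{[m]}=H$. For $t\in[0,1]^m$ and $a\in L$ we put
\[
  \Psi(t)=\sum_{S\subset[m]}\ \prod_{i\in S}t_i\prod_{i\notin S}(1-t_i)\ P_{M_S},
  \qquad Q(a)=\Psi(\rho(a)).
\]
A set $S$ is compatible with $a$ (with respect to $\rho$) if
$\{i:\rho_i(a)=1\}\subset S\subset\{i:\rho_i(a)>0\}$. For $\bu,\bv\in H^r$ we put
\[
  \Delta(\bu,\bv)=\min_{a\in L}
  \big(\langle(I-Q(a))\bu,\bu\rangle+\langle Q(a)\bv,\bv\rangle\big).
\]
\end{definition}

\begin{remark}
Each partial derivative of $\Psi$ is an average of projections
$P_{M_{S\cup\{i\}}}-P_{M_S}$. Hence $\Psi$ is increasing and
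\begin{equation}
\label{eq:lip}
  \|\Psi(t)-\Psi(t')\|\leq\|t-t'\|_1.
\end{equation}
Thus $Q$ is continuous and increasing, and $Q(a)$ is a convex combination of the
projections $P_{M_S}$ with $S$ compatible with $a$.
\end{remark}

The operators $Q(a)$ of the successive models will converge to invariant
projections. To exclude other invariant subspaces we will make $\Delta$ small at
every pair which is close to a pair with small $G_{T'}$ in the next model. This
can be done when $M_S=\sum_{i\in S}K_i$ for some direct sum decomposition
$K_1\dotplus\dots\dotplus K_m$, and Section \ref{sec:free} brings any increasing
family into this position. The price is that all the $2^m$ sums stay invariant,
also those for which $S$ is compatible with no element of $L$. In Section
\ref{sec:round} we rebuild the model so that each of them looks like an average
of the operators $Q(a)$. We begin with a method of producing extensions which
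keeps invariant subspaces.

\section{Splitting}
\label{sec:split}
The identity $X^N=cY$ in the next proof is a variant of the device used to join
chains in \cite[Lemma 2.4]{Badea}.

\begin{lemma}
\label{lem:root}
Let $T$ be a nilpotent operator on a finite dimensional Hilbert space $H$, let
$N\geq2$ and $\eps>0$. For a subspace $M\subset H$ let $\widetilde M$ be the
vector space $M\times\dots\times M$ with $N$ factors. There are a Hilbert norm on
$\widetilde H$, a nilpotent operator $T'$ on $\widetilde H$ and a polynomial $q$
divisible by $t^N$ such that:
\begin{enumerate}[leftmargin=2\parindent]
\item The $N$ factors are mutually orthogonal and the first one carries the norm
      of $H$. We identify it with $H$ and write $\widetilde H=H\oplus F$.
\item We have $\|T'-T\oplus0\|<\eps$ and $\|q(T')-T\oplus0\|<\eps$.
\item If $M\in\Lat T$, then $\widetilde M\in\Lat T'$.
\end{enumerate}
\end{lemma}
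\begin{proof}
Let $\tau=\eps/3$ and let $|\cdot|$ be the norm of Lemma \ref{lem:nil}(1) for
$\tau$. Choose $c>0$ such that $c\|Tx\|\leq\tau^N|x|$ for $x\in H$. For
$v=(v_0,\dots,v_{N-1})$ put
\[
  \|v\|^2=\|v_0\|^2+\sum_{j=1}^{N-1}\tau^{2j}|v_j|^2,
\]
\[
  Xv=(cTv_{N-1},v_0,\dots,v_{N-2}),\qquad Yv=(Tv_0,\dots,Tv_{N-1}).
\]
Then $\|X\|\leq\tau$, $\|Y-T\oplus0\|\leq\tau$ and $X^N=cY$. In particular $X$ is
nilpotent, and so is $T'=X+Y=X+c^{-1}X^N$. The formal power series
$t+c^{-1}t^N$ has an inverse with respect to composition. Truncating it we get
a polynomial $h$ with $h(0)=0$ and $h(T')=X$. Then $q=c^{-1}h^N$ satisfies
$q(T')=Y$. Finally, if $M\in\Lat T$, then $\widetilde M$ is invariant for $X$ and
$Y$.
\end{proof}

\begin{proposition}
\label{prop:split}
Let $T$ be a nilpotent operator on a finite dimensional Hilbert space
$H=K_1\dotplus\dots\dotplus K_k$, where $K_s\in\Lat T$. Let $\B$ be the algebra
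of all operators which act on each $K_s$ as some element of $\A(T|_{K_s})$, and
let $\eps>0$. There are spaces $\widetilde K_s=K_s\oplus F_s$ as in Lemma
\ref{lem:root} and a nilpotent operator $T'$ on
\[
  H'=H\oplus F_1\oplus\dots\oplus F_k=\widetilde K_1\dotplus\dots\dotplus\widetilde K_k
\]
such that:
\begin{enumerate}[leftmargin=2\parindent]
\item We have $\|T'-T\oplus0\|<\eps$.
\item For every $B\in\B$ with $\|B\|\leq1$ there is $A\in\A_1(T')$ with
      $\|A-B\oplus0\|<\eps$.
\item If $M\in\Lat T$ and $M\subset K_s$, then the subspace
      $\widetilde M\subset\widetilde K_s$ is invariant for $T'$. It is the
      orthogonal sum of $M$ and a subspace of $F_s$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $T_s=T|_{K_s}$ and $\eta>0$. We apply Lemma \ref{lem:root} to
$T_1,\dots,T_k$ in turn and get operators $T_s'$ and polynomials $q_s$. At step
$s$ we take $N$ larger than $\dim H$ and than $\dim\widetilde K_t$ for all $t<s$.
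For $t<s$ this gives $q_s(T_t')=0$ and $q_t(T_s\oplus0)=0$. By the latter
equality we can take the accuracy at step $s$ smaller than $\eta$ and so small
that $\|q_t(T_s')\|<\eta$ for all $t<s$.

Let $T'$ act as $T_s'$ on $\widetilde K_s$. Then (3) holds. Let $\Pi_s$ be the
projection of $H$ onto $K_s$ along the other summands. The norm of $H'$ is
equivalent to the norm of the orthogonal sum of the $\widetilde K_s$, with
constants depending only on the decomposition of $H$. So there is $C$,
independent of $\eta$, with
\[
  \|T'-T\oplus0\|\leq C\eta,\qquad \|q_s(T')-T\Pi_s\oplus0\|\leq C\eta.
\]
Every $B\in\B$ with $\|B\|\leq1$ equals $\sum_sp_s(T\Pi_s)$, where $p_s(0)=0$
and the degrees and coefficients of the $p_s$ are bounded independently of $B$.
If $\eta$ is small, then (1) holds and the operator $\sum_sp_s(q_s(T'))$ is at
distance less than $\eps/2$ from $B\oplus0$. Dividing it by its norm if
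necessary, we get (2).
\end{proof}

\section{Making the subspaces independent}
\label{sec:free}
In the next proposition nothing is assumed about sums or intersections of the
subspaces $M_S$.

\begin{proposition}
\label{prop:free}
Let $T$ be a nilpotent operator on a finite dimensional Hilbert space $H$, let
$(M_S)_{S\subset[m]}$ be an increasing family in $\Lat T$ with $M_\emptyset=0$ and
$M_{[m]}=H$, and let $\eps>0$. There are a finite dimensional Hilbert space
$E=H\oplus F$, a nilpotent operator $T'$ on $E$ with $\|T'-T\oplus0\|<\eps$, and a
decomposition $E=K_1\dotplus\dots\dotplus K_m$ with $K_i\in\Lat T'$ such that,
with $K_S=\sum_{i\in S}K_i$,
\[
  \|P_HP_{K_S}|_H-P_{M_S}\|<\eps\qquad\text{for every }S\subset[m].
\]
\end{proposition}
\begin{proof}
Let $E$ be the vector space of all families $v=(v_{S,i})_{i\in S\subset[m]}$
with $v_{S,i}\in M_S$, and let $T'$ act as $T$ in every entry. Let $K_i$ consist
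of the families which vanish unless the second index is $i$. Put
\[
  E_0=\{v:v_{S,i}=v_S\text{ does not depend on }i\},\qquad
  W=\Big\{v:\sum_{i\in S}v_{S,i}=0\text{ for all }S\Big\},
\]
and define $\pi\colon E_0\to H$ by $\pi v=\sum_Sv_S$. An element of $E_0$ lies in
$K_S$ if and only if $v_{S'}=0$ for all $S'\not\subset S$. As the family is
increasing, it follows that
\begin{equation}
\label{eq:pi}
  \pi(K_S\cap E_0)=M_S.
\end{equation}
We identify $H$ with the set of those $v\in E_0$ for which $v_S=0$ unless
$S=[m]$, and we put $Z=\ker\pi$. Then $E=H\dotplus Z\dotplus W$, all three
summands are invariant for $T'$, and $T'|_H=T$. By Lemma \ref{lem:nil}(1) there
are Hilbert norms $|\cdot|$ on $Z$ and on $W$ in which $T'$ has norm at most
$\eps/2$. For $\alpha>0$ we equip $E$ with the norm
\[
  \|h+z+w\|_\alpha^2=\|h\|^2+\alpha^2|z|^2+\alpha^{-2}|w|^2.
\]
Then $\|T'-T\oplus0\|\leq\eps/2$ for every $\alpha$.

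Fix $S$ and $x\in H$, and let $d_\alpha$ be the distance from $x$ to $K_S$ in
this norm. By \eqref{eq:pi} there is $z\in Z$ with $P_{M_S}x+z\in K_S$, so
$\limsup_{\alpha\to0}d_\alpha\leq\dist(x,M_S)$. On the other hand, by
\eqref{eq:pi} the linear map $h+z+w\mapsto(I-P_{M_S})h$ vanishes at those
elements of $K_S$ for which $w=0$. So there is $C$ such that
$\dist(h,M_S)\leq C|w|$ whenever $h+z+w\in K_S$. For such a vector
\[
  \dist(x,M_S)\leq\|x-h\|+C|w|
  \leq(1+C^2\alpha^2)^{1/2}\,\|x-(h+z+w)\|_\alpha.
\]
Hence $d_\alpha\to\dist(x,M_S)$ as $\alpha\to0$. This means that the quadratic
form of the compression of $P_{K_S}$ to $H$ converges pointwise to that of
$P_{M_S}$. Since $H$ is finite dimensional, any small $\alpha$ will do.
\end{proof}

\section{Rounding}
\label{sec:round}
This is the only section in which we use that $L$ is a lattice. Fix a model and
define
\[
  d(a,b)=\max\Big\{\max_{i\in[m]}\big(\rho_i(a)-\rho_i(b)\big),\
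         \sup_{n\in\N}2^{-n}\big(\phi_n(a)-\phi_n(b)\big)\Big\}.
\]
The function $d$ is continuous and non-negative, it satisfies
$d(a,c)\leq d(a,b)+d(b,c)$, and $d(a,b)=0$ if and only if $a\leq b$. Hence
$\max\{d(a,b),d(b,a)\}$ is a metric which defines the topology of $L$.

\begin{lemma}
\label{lem:interpolation}
For every $t>0$ there is $t'\in(0,t]$ with the following property. If
$A,B\subset L$ are non-empty and $d(a,b)\leq t'$ for all $a\in A$, $b\in B$, then
there is $c\in L$ with $d(a,c)\leq t$ and $d(c,b)\leq t$ for all $a\in A$,
$b\in B$.
\end{lemma}
\begin{proof}
Otherwise there are counterexamples $A_n,B_n$ with $t'\to0$. We may assume that
these sets are closed and that they converge in the Hausdorff metric to sets $A$
and $B$. Then $a\leq b$ for all $a\in A$ and $b\in B$, so $c=\sup A$ satisfies
$d(a,c)=d(c,b)=0$. This $c$ works for $A_n$ and $B_n$ when $n$ is large, a
contradiction.
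\end{proof}

\begin{proposition}
\label{prop:round}
Let $\tau>0$. There are a tuple $\rho'=(\rho_1',\dots,\rho_{m'}')$ of coordinates
and increasing maps $R_1,\dots,R_k$ from the subsets of $[m']$ to the subsets of
$[m]$, with $R_s(\emptyset)=\emptyset$ and $R_s([m'])=[m]$, such that the
operators
\[
  \overline P_S=\frac1k\sum_{s=1}^kP_{M_{R_s(S)}},\qquad S\subset[m'],
\]
have the following properties:
\begin{enumerate}[leftmargin=2\parindent]
\item If $S$ is compatible with $a$ with respect to $\rho'$, then
      $\|\overline P_S-Q(a)\|\leq\tau$.
\item For every $S$ there is a convex combination $\overline Q$ of operators
      $Q(a)$, $a\in L$, with $\|\overline P_S-\overline Q\|\leq\tau$.
\end{enumerate}
\end{proposition}
\begin{proof}
Choose an integer $q\geq2m/\tau$ and put $J=2q$. Let $t_1=1/J$, let $t_{j+1}$ be
the number $t'$ which Lemma \ref{lem:interpolation} gives for $t=t_j$, and let
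$\delta=t_{J+1}/3$. Take a finite $\delta$-net in $L$ containing $\one$, and let
$b_1,\dots,b_{m'}$ be those of its points which satisfy $d(b_i,\zero)\geq2\delta$.
The point $\one$ is among them, since $d(\one,\zero)=1$. Let $\psi$ be a
continuous non-increasing function equal to $1$ on $[0,\delta]$ and to $0$ on
$[2\delta,\infty)$. Then $\rho_i'(a)=\psi(d(b_i,a))$ is a coordinate.

For $S\subset[m']$ and $j\leq J+1$ put
\begin{align*}
  B(S)&=\{b\in L:d(b_i,b)\leq2\delta\text{ for all }i\in S\},\\
  A_j(S)&=\{a\in L:d(a,b)\leq t_j\text{ for all }b\in B(S)\},\\
  \Phi_j(S)&=\sup\{\rho(a):a\in A_j(S)\}\in[0,1]^m.
\end{align*}
Suprema and inequalities in $\R^m$ are taken coordinatewise. We have
$\one\in B(S)$ and $\zero\in A_j(S)$, and $\Phi_j(S)$ increases with $S$.

First let $S$ be compatible with $a$. Then $a\in B(S)$, so $d(a',a)\leq1/J$ for
all $a'\in A_j(S)$. Let $b_*$ be a point of the net within $\delta$ of $a$, and
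let $b\in B(S)$. If $b_*=b_i$, then $i\in S$ and so $d(b_*,b)\leq2\delta$.
Otherwise $d(b_*,b)\leq d(b_*,\zero)<2\delta$. In both cases
$d(a,b)\leq3\delta$, which shows that $a\in A_j(S)$. Therefore
\begin{equation}
\label{eq:compatible}
  \rho(a)\leq\Phi_j(S)\leq\rho(a)+\tfrac1J.
\end{equation}

Now let $S$ be arbitrary and $j\leq J$. Lemma \ref{lem:interpolation}, applied to
$A_{j+1}(S)$ and $B(S)$, gives $c_j\in A_j(S)$ with $d(a,c_j)\leq1/J$ for all
$a\in A_{j+1}(S)$. Hence
\[
  0\leq\Phi_j(S)-\rho(c_j)\leq\Phi_j(S)-\Phi_{j+1}(S)+\tfrac1J.
\]
The differences on the right telescope, so
\begin{equation}
\label{eq:arbitrary}
  \frac1J\sum_{j=1}^J\|\Phi_j(S)-\rho(c_j)\|_1\leq\frac{2m}J=\frac mq.
\end{equation}

We index the maps $R_s$ by the pairs $s=(j,\omega)$ with $j\in[J]$ and
$\omega\in\{\frac1q,\frac2q,\dots,1\}^m$, and we put
\[
  R_{j,\omega}(S)=\{i\in[m]:\omega_i\leq\Phi_j(S)_i\}.
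\]
These maps are increasing. The sets $\emptyset$ and $[m']$ are compatible with
$\zero$ and $\one$ respectively, so by \eqref{eq:compatible} they are mapped to
$\emptyset$ and $[m]$. The average of $P_{M_{R_{j,\omega}(S)}}$ over $\omega$ is
the value of $\Psi$ at the point obtained from $\Phi_j(S)$ by rounding each
coordinate down to a multiple of $1/q$. By \eqref{eq:lip},
\[
  \Big\|\overline P_S-\frac1J\sum_{j=1}^J\Psi(\Phi_j(S))\Big\|\leq\frac mq.
\]
Using \eqref{eq:lip} once more, we get (1) from \eqref{eq:compatible}, and (2)
with $\overline Q=\frac1J\sum_jQ(c_j)$ from \eqref{eq:arbitrary}.
\end{proof}

\section{The inductive step}
We now combine the three previous sections.

\begin{proposition}
\label{prop:step}
Suppose that we are given a model $(H,T,\rho,(M_S))$, a coordinate $\phi$, an
integer $r\geq1$ and $\eps\in(0,1)$. There are a model $(H',T',\rho',(M_S'))$,
with associated map $Q'$, and a number $\mu>0$ such that:
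\begin{enumerate}[leftmargin=2\parindent]
\item The operator $T'$ is an $\eps$-extension of $T$.
\item If $S$ is compatible with $a$ with respect to $\rho'$, then the
      compression of $P_{M_S'}$ to $H$ is within $\eps$ of $Q(a)$.
\item There is a unit vector $e\in H'$, orthogonal to $H$, with
      $\langle Q'(a)e,e\rangle=\phi(a)$ for all $a\in L$.
\item Let $\bu,\bv\in H^r$ have norm at most $1$ and let $\delta\in[0,1]$. If
      there are $\bx,\by\in(H')^r$ with $\|\bx-\bu\|\leq\delta$,
      $\|\by-\bv\|\leq\delta$ and $G_{T'}(\bx,\by)\leq\mu$, then
      $\Delta(\bu,\bv)\leq4\delta^2+\eps$.
\end{enumerate}
\end{proposition}
\begin{proof}
Put $\tau=\eps/16$ and let $\rho_1',\dots,\rho_{m'}'$, $R_1,\dots,R_k$ and
$\overline P_S$ be given by Proposition \ref{prop:round}. We pass from $T$ to
$T'$ in four steps.
\begin{enumerate}[label=(\alph*),leftmargin=2\parindent]
\item Apply Proposition \ref{prop:split}, with accuracy $\tau$, to
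      $T\oplus\dots\oplus T$ on the orthogonal sum of $2k$ copies of $H$. We get
      a $\tau$-extension $T_1$ of $T$. It acts on $E^-\oplus E^+$, where the
      invariant subspace $E^-$ is the sum of the first $k$ enlarged copies and
      $E^+$ is the sum of the other $k$. In each of $E^\pm$ let $M_S^\pm$ be the
      sum over $s\in[k]$ of the subspaces $\widetilde{M_{R_s(S)}}$, the $s$-th one
      taken in the $s$-th copy. These are increasing families in $\Lat T_1$
      which run from $0$ to $E^\pm$. Let $V_\pm\colon H\to E^\pm$ be the
      isometries $x\mapsto k^{-1/2}(x,\dots,x)$. Then $x\in H$ is identified with
      $(V_-x+V_+x)/\sqrt2$, and $V_\pm^*P_{M_S^\pm}V_\pm=\overline P_S$.

\item Apply Proposition \ref{prop:free} to $T_1|_{E^-}$ and to $T_1|_{E^+}$, with
      these families. We get spaces
      $H^\pm=K_1^\pm\dotplus\dots\dotplus K_{m'}^\pm$ containing $E^\pm$ and a
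      nilpotent operator $T_2$ on $H^-\oplus H^+$ which leaves every $K_i^\pm$
      invariant. If the accuracy is small enough, then $T_2$ is a
      $\tau$-extension of $T_1$ (Remark \ref{rem:ext}) and
      \begin{equation}
      \label{eq:pieces}
        \|V_\pm^*P_{K_S^\pm}V_\pm-\overline P_S\|\leq\tau
        \qquad\text{for every }S\subset[m'].
      \end{equation}

\item Put $K_i=K_i^-\oplus K_i^+$ and let $\Pi_i$ be the projection onto $K_i$
      along the other $K_j$. Apply Lemma \ref{lem:nil}(3) to $T_2|_{K_i}$ and
      $K_i^-$, for every $i$. With a small enough accuracy we get a
      $\tau$-extension $T_3$ of $T_2$ on the same space, which leaves every $K_i$
      invariant and satisfies $\A(T_3)x\supset K_i^-$ for all
      $x\in K_i\setminus K_i^-$. Let $\B$ be the algebra associated in
      Proposition \ref{prop:split} with $T_3$ and
      $K_1\dotplus\dots\dotplus K_{m'}$.

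      Suppose that $G_\B(\bx,\by)=0$. Let $S$ be the set of those $i$ for which
      $\Pi_ix_j\notin K_i^-$ for some $j$. Then $P_{H^+}x_j\in K_S^+$ for every
      $j$. For $i\in S$ and a suitable $j$ we have
      $\B x_j\supset\A(T_3)\Pi_ix_j\supset K_i^-$, so every $y_l$ is orthogonal
      to $K_S^-$. Hence $G_\B$ is positive on the compact set of those pairs of
      $r$-tuples of norm at most $2$ for which no $S$ satisfies
      \begin{equation}
      \label{eq:separated}
        \|(P_{H^+}-P_{K_S^+})\bx\|<\tau\quad\text{and}\quad
        \|P_{K_S^-}\by\|<\tau.
      \end{equation}
      So there is $\mu>0$ such that \eqref{eq:separated} holds for some $S$
      whenever $\|\bx\|,\|\by\|\leq2$ and $G_\B(\bx,\by)\leq2\mu$.

\item Apply Proposition \ref{prop:split} to $T_3$ and
      $K_1\dotplus\dots\dotplus K_{m'}$, with accuracy $\min\{\tau,\mu/(4r)\}$.
      We get an operator $T_4$ on
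      $\widetilde K_1\dotplus\dots\dotplus\widetilde K_{m'}$. It is a
      $\tau$-extension of $T_3$, because $\A(T_3)\subset\B$. Let $H'$ be the
      orthogonal sum of this space and of a line $\widetilde K_{m'+1}=\K e$ with
      $\|e\|=1$. Put
      \[
        T'=T_4\oplus0,\qquad \rho'=(\rho_1',\dots,\rho_{m'}',\phi),\qquad
        M_S'=\sum_{i\in S}\widetilde K_i\quad\text{for }S\subset[m'+1].
      \]
\end{enumerate}

This is a model, and (1) follows from Remark \ref{rem:ext}. Property (3) holds
because $P_{M_S'}e$ equals $e$ if $m'+1\in S$ and equals $0$ otherwise. With
$S_0=S\cap[m']$, the compression of $P_{M_S'}$ to $H$ is
\[
  \tfrac12\big(V_-^*P_{K_{S_0}^-}V_-+V_+^*P_{K_{S_0}^+}V_+\big).
\]
So (2) follows from \eqref{eq:pieces} and Proposition \ref{prop:round}(1).

Let $\bu,\bv,\bx,\by$ be as in (4), and let $\bx_0,\by_0$ be the orthogonal
projections of $\bx,\by$ onto $H^-\oplus H^+$. All these tuples have norm at most
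$2$. By Proposition \ref{prop:split}(2),
\[
  G_\B(\bx_0,\by_0)\leq G_{T'}(\bx,\by)+\frac\mu{4r}\cdot r\|\bx\|\|\by\|\leq2\mu.
\]
So $\bx_0,\by_0$ satisfy \eqref{eq:separated} for some $S$. Since
$P_{H^+}\bu=V_+\bu/\sqrt2$ and $P_{H^-}\bv=V_-\bv/\sqrt2$, we get
\[
  \|(I-P_{K_S^+})V_+\bu\|^2\leq2(\delta+\tau)^2,\qquad
  \|P_{K_S^-}V_-\bv\|^2\leq2(\delta+\tau)^2.
\]
Take $\overline Q$ from Proposition \ref{prop:round}(2). By \eqref{eq:pieces} it
is within $2\tau$ of both operators $V_\pm^*P_{K_S^\pm}V_\pm$. As it is a convex
combination of operators $Q(a)$,
\[
  \Delta(\bu,\bv)
  \leq\langle(I-\overline Q)\bu,\bu\rangle+\langle\overline Q\bv,\bv\rangle
  \leq4(\delta+\tau)^2+4\tau\leq4\delta^2+\eps.\qedhere
\]
\end{proof}

\section{Construction of the operator}
We define a sequence of models, with spaces $H_n$, operators $T_n$ and
associated maps $Q_n$ and $\Delta_n$. The first one has $H_0=\K$, $T_0=0$ and the
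single coordinate $\phi_0$.

Assume that the $n$-th model has been defined. Let $d_n=\dim H_n$ and let
$\eta_n$ be the number which Lemma \ref{lem:nil}(2) gives for $T_n$ and $2^{-n}$.
Choose $\eps_n>0$ such that
\[
  2\eps_n<\min\Big\{\eta_n,\frac{2^{-nd_n}}{d_n}\Big\}
  \qquad\text{and, if }n\geq1,\qquad
  2\eps_n\leq\min\Big\{\eps_{n-1},\frac{\mu_{n-1}}{6n}\Big\}.
\]
Proposition \ref{prop:step}, applied with $\phi=\phi_n$, $r=n+1$ and
$\eps=\eps_n$, gives the next model, a number $\mu_n$ and a unit vector
$e_n\in H_{n+1}$ orthogonal to $H_n$. The numbers
$\sigma_n=\sum_{j\geq n}\eps_j$ are at most $2\eps_n$, so
\begin{equation}
\label{eq:sigma}
  \sigma_n<\eta_n,\qquad d_n\sigma_n\leq2^{-nd_n},\qquad
  (n+1)\sigma_{n+1}\leq\frac{\mu_n}6.
\end{equation}
By Remark \ref{rem:ext}, $T_N$ is a $\sigma_n$-extension of $T_n$ for all $N>n$.
In particular $\|T_N\|\leq\sigma_0\leq1$.

Let $\HH$ be the completion of $\bigcup_nH_n$ and let $P_n=P_{H_n}$. This is a
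separable Hilbert space, and it is infinite dimensional because the vectors$e_n$ are orthonormal. Let $A$ be an operator on $H_n$. On each space
$H_N=H_n^k\oplus F$ with $N>n$ it induces the operator
$A\oplus\dots\oplus A\oplus0$. These operators extend one another, and so do
their adjoints. Hence they define an operator $\widehat A$ on $\HH$, and every
$H_N$ with $N\geq n$ reduces $\widehat A$. The map $A\mapsto\widehat A$ is an
isometric homomorphism and $\widehat A|_{H_n}=A$. By Definition \ref{def:ext}(1)
we have $\|\widehat T_{n+1}-\widehat T_n\|<\eps_n$. So the limit
\[
  T=\lim_{n\to\infty}\widehat T_n
\]
exists in norm, $\|T\|\leq1$ and $\|T-\widehat T_n\|\leq\sigma_n$.

\begin{proposition}
\label{prop:limit}
The operator $T$ is quasinilpotent. If $M\in\Lat T$, $x\in M$ and $y\perp M$,
then
\[
  \lim_{n\to\infty}g_{T_n}(P_nx,P_ny)=0.
\]
\end{proposition}
\begin{proof}
Since $T_n^{d_n}=0$, from \eqref{eq:sigma} we get
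$\|T^{d_n}\|\leq d_n\sigma_n\leq2^{-nd_n}$. So the spectral radius of $T$ is zero.

Let $A\in\A_1(T_n)$. As $\sigma_n<\eta_n$, the operator $\widehat A$ is within
$2^{-n}$ of an element of $\A(T)$, and so
$|\langle\widehat Ax,y\rangle|\leq2^{-n}\|x\|\|y\|$. Since $H_n$ reduces
$\widehat A$, it follows that
\[
  |\langle AP_nx,P_ny\rangle|\leq2^{-n}\|x\|\|y\|+\|x-P_nx\|\,\|y-P_ny\|.\qedhere
\]
\end{proof}

\section{The projections \texorpdfstring{$Q(a)$}{Q(a)}}
By Proposition \ref{prop:step}(2), the compression of $Q_{n+1}(a)$ to $H_n$ is
within $\eps_n$ of $Q_n(a)$. Hence, for a fixed $n$, the compressions of $Q_N(a)$
to $H_n$ converge as $N\to\infty$, uniformly in $a$. The limits are the
compressions of one operator $Q(a)$ on $\HH$, with $0\leq Q(a)\leq I$ and
\begin{equation}
\label{eq:Q}
  \|P_nQ(a)|_{H_n}-Q_n(a)\|\leq\sigma_n.
\end{equation}
The map $Q$ is increasing and continuous in the weak operator topology.

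\begin{proposition}
\label{prop:Q}
The map $Q$ has the following properties:
\begin{enumerate}[leftmargin=2\parindent]
\item Every $Q(a)$ is an orthogonal projection, and $Q$ is continuous in the
      strong operator topology.
\item The range of $Q(a)$ is invariant for $T$.
\item We have $Q(a)\leq Q(b)$ if and only if $a\leq b$. If $a<b$, then
      $Q(b)-Q(a)$ has infinite rank.
\end{enumerate}
\end{proposition}
\begin{proof}
\begin{enumerate}[leftmargin=2\parindent]
\item Let $x\in H_n$ be a unit vector. In the $(n+1)$-st model take the smallest
      set compatible with $a$, and let $E$ be the projection onto the
      corresponding subspace. The operator $Q_{n+1}(a)$ is a convex combination
      of projections onto subspaces containing this one, so $EQ_{n+1}(a)=E$. By
      \eqref{eq:Q} and Proposition \ref{prop:step}(2),
      \[
        \|Q(a)x\|\geq\|EP_{n+1}Q(a)x\|\geq\|Ex\|-\sigma_{n+1},\qquad
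        \|Ex\|^2=\langle Ex,x\rangle\geq\langle Q(a)x,x\rangle-2\sigma_n.
      \]
      Keeping $x$ fixed and letting $n\to\infty$, we get
      $\|Q(a)x\|^2\geq\langle Q(a)x,x\rangle$. Thus $Q(a)^2\geq Q(a)$, and $Q(a)$
      is a projection. On projections the weak and the strong operator
      topologies agree.

\item Let $x,y\in H_n$ have norm at most $1$. If $E$ is the projection onto an
      invariant subspace of $T_n$, then
      $\langle T_nx,y\rangle=\langle T_n(I-E)x,y\rangle+\langle T_nEx,Ey\rangle$,
      and so
      \[
        |\langle T_nx,y\rangle|^2
        \leq2\langle(I-E)x,x\rangle+2\langle Ey,y\rangle.
      \]
      Taking a convex combination we may replace $E$ by $Q_n(a)$. In the limit
      the same inequality holds for $T$, $Q(a)$ and all $x,y$ in the unit ball
      of $\HH$. So $\langle Tx,y\rangle=0$ whenever $Q(a)x=x$ and $Q(a)y=0$.

\item Let $a\not\leq b$. By Proposition \ref{prop:coordinates} there is $c>0$
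      such that $\phi_n(a)-\phi_n(b)=c$ for infinitely many $n$. For these $n$,
      Proposition \ref{prop:step}(3) and \eqref{eq:Q} give
      \[
        \langle(Q(a)-Q(b))e_n,e_n\rangle\geq c-2\sigma_{n+1}.
      \]
      Hence $Q(a)\not\leq Q(b)$, and $Q(a)-Q(b)$ is not compact because the $e_n$
      are orthonormal. As $Q$ is increasing, both claims follow.\qedhere
\end{enumerate}
\end{proof}

\section{The operator \texorpdfstring{$T$}{T} has no other invariant subspaces}
We can now prove the main result.

\begin{theorem*}
Let $L$ be a compact lattice. On the real or complex separable infinite
dimensional Hilbert space there is a quasinilpotent operator $T$ for which there
is an order isomorphism of $L$ onto $\Lat T$ which is also a homeomorphism.
Moreover, if $M\subsetneq M'$ belong to $\Lat T$, then $M'/M$ is infinite
dimensional.
\end{theorem*}
\begin{proof}
Let $T$ and $Q$ be as above. Since $L$ is compact, by Propositions
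\ref{prop:limit} and \ref{prop:Q} it remains to show that every $M\in\Lat T$ is
the range of some $Q(a)$.

Take tuples $\bx\in M^r$ and $\by\in(M^\perp)^r$ of norm at most $1$ and consider
the continuous function
\[
  f(a)=\langle(I-Q(a))\bx,\bx\rangle+\langle Q(a)\by,\by\rangle,\qquad a\in L.
\]
We claim that it has a zero. Put
$\delta_n=\max\{\|\bx-P_n\bx\|,\|\by-P_n\by\|\}$, and fix $n\geq r$ so large that
$\delta_n\leq1/2$. Adding zero entries, we regard $\bx$ and $\by$ as
$(n+1)$-tuples. By Proposition \ref{prop:limit} there is $N>n+1$ with
\[
  G_{T_N}(P_N\bx,P_N\by)\leq\frac{\mu_n}6.
\]
The operator $T_N$ is a $\sigma_{n+1}$-extension of $T_{n+1}$. We apply Lemma
\ref{lem:average} to $P_N\bx$, $P_N\by$ and to $\bu=P_n\bx$, $\bv=P_n\by$. In view
of \eqref{eq:sigma} it gives tuples $\bx',\by'$ of vectors of $H_{n+1}$ with
\[
  \|\bx'-\bu\|\leq2\delta_n,\qquad\|\by'-\bv\|\leq2\delta_n,\qquad
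  G_{T_{n+1}}(\bx',\by')\leq\mu_n.
\]
Proposition \ref{prop:step}(4) now yields
$\Delta_n(\bu,\bv)\leq16\delta_n^2+\eps_n$. Therefore, by \eqref{eq:Q},
\[
  \min_{a\in L}f(a)\leq\Delta_n(\bu,\bv)+2\sigma_n+4\delta_n
  \leq16\delta_n^2+\eps_n+2\sigma_n+4\delta_n.
\]
The right-hand side tends to $0$, which proves the claim.

Thus the closed subsets $\{a:Q(a)x=x\}$, $x\in M$, and $\{a:Q(a)y=0\}$,
$y\in M^\perp$, of the compact space $L$ have the finite intersection property.
For $a$ in their intersection we have $Q(a)=P_M$.
\end{proof}

\begin{corollary}
Let $H$ be a separable infinite dimensional Hilbert space and let $L$ be a
lattice with at least two elements.
\begin{enumerate}[leftmargin=2\parindent]
\item There is an operator $T$ on $H$ such that $\Lat T$ is compact in the
      strong operator topology and isomorphic to $L$ if and only if some
      topology makes $L$ a compact lattice.
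\item If $L$ is finite, then it is isomorphic to $\Lat T$ for some operator $T$
      on $H$.
\item If $L$ is a chain, then it is isomorphic to $\Lat T$ for some operator $T$
      on $H$ if and only if it is order isomorphic to a closed subset of $[0,1]$.
\end{enumerate}
\end{corollary}
\begin{proof}
All the existence statements follow from the Theorem. The necessity in (1) holds
because on the projections of $H$ the strong operator topology is metrizable and
the order is closed. For the necessity in (3) let $(f_n)_{n\geq1}$ be an
orthonormal basis of $H$. The function $M\mapsto\sum_n2^{-n}\|P_Mf_n\|^2$ is
strictly increasing on the chain $\Lat T$. Its range is closed, because every
sequence in a chain has a monotone subsequence, and a monotone sequence in
$\Lat T$ converges to its supremum or infimum.
\end{proof}

For chains the subspaces themselves can be prescribed. Recall that a nest is a
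chain of closed subspaces which contains $0$ and the whole space and is closed
under intersections and closed spans.

\begin{corollary}
Let $\mathcal N$ be a nest in a separable infinite dimensional complex Hilbert
space such that $N'/N$ is infinite dimensional whenever $N\subsetneq N'$ belong
to $\mathcal N$. Then $\mathcal N=\Lat T$ for some quasinilpotent operator $T$.
\end{corollary}
\begin{proof}
As in the previous proof, $\mathcal N$ is order isomorphic to a closed subset of
$[0,1]$. The Theorem gives a quasinilpotent operator $T_0$ and an order
isomorphism of $\Lat T_0$ onto $\mathcal N$, which preserves the dimensions of
all the quotients $N'/N$. By Davidson's similarity theorem \cite{Davidson}, every
such isomorphism between nests in separable Hilbert spaces is implemented by an
invertible operator $W$. We take $T=WT_0W^{-1}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Atzmon}
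A.~Atzmon.
\newblock An operator without invariant subspaces on a nuclear Fréchet space.
\newblock {\em Ann. of Math. (2)}, 117(3):669--694, 1983.

\bibitem{Badea}
C.~Badea.
\newblock Quasinilpotent and quasidiagonal operators without invariant subspaces
on real and complex Hilbert spaces.
\newblock arXiv:2612.11974, 2026.

\bibitem{BD}
J.~Barría and K.~R. Davidson.
\newblock Unicellular operators.
\newblock {\em Trans. Amer. Math. Soc.}, 284:229--246, 1984.

\bibitem{BF}
L.~Brickman and P.~A. Fillmore.
\newblock The invariant subspace lattice of a linear transformation.
\newblock {\em Canad. J. Math.}, 19:810--822, 1967.

\bibitem{Claude}
Claude (Anthropic).
\newblock Preprint, with a Lean formalization, constructing an operator on
$\ell^2$ without non-trivial closed invariant subspaces, December 2026.
\newblock Cited after \cite{Badea} and \cite{MG}.

\bibitem{Davidson}
K.~R. Davidson.
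\newblock Similarity and compact perturbations of nest algebras.
\newblock {\em J. Reine Angew. Math.}, 348:72--87, 1984.

\bibitem{Domar}
Y.~Domar.
\newblock Translation invariant subspaces of weighted $l^p$ and $L^p$ spaces.
\newblock {\em Math. Scand.}, 49:133--144, 1981.

\bibitem{Don}
W.~F. Donoghue.
\newblock The lattice of invariant subspaces of a completely continuous
quasi-nilpotent transformation.
\newblock {\em Pacific J. Math.}, 7:1031--1035, 1957.

\bibitem{Enflo}
P.~Enflo.
\newblock On the invariant subspace problem for Banach spaces.
\newblock {\em Acta Math.}, 158(3-4):213--313, 1987.

\bibitem{Gol}
M.~Goliński.
\newblock Invariant subspace problem for classical spaces of functions.
\newblock {\em J. Funct. Anal.}, 262(3):1251--1273, 2012.

\bibitem{GP}
M.~Goliński and A.~Przestacki.
\newblock The invariant subspace problem for the space of smooth functions on
the real line.
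\newblock arXiv:1905.10213, 2019.

\bibitem{MG}
D.~Mathur and D.~Gupta.
\newblock Quasinilpotent counterexamples to the invariant subspace problem on
reflexive $L^p$ spaces.
\newblock arXiv:2612.12033, 2026.

\bibitem{Menet}
Q.~Menet.
\newblock Invariant subspaces for Fréchet spaces without continuous norm.
\newblock arXiv:2007.02672, 2020.

\bibitem{Nachbin}
L.~Nachbin.
\newblock {\em Topology and order}.
\newblock Van Nostrand, Princeton, 1965.

\bibitem{RR}
H.~Radjavi and P.~Rosenthal.
\newblock {\em Invariant subspaces}.
\newblock Springer, New York, 1973.

\bibitem{Read}
C.~J. Read.
\newblock A solution to the invariant subspace problem on the space $l_1$.
\newblock {\em Bull. London Math. Soc.}, 17(4):305--317, 1985.

\bibitem{Ros}
P.~Rosenthal.
\newblock Examples of invariant subspace lattices.
\newblock {\em Duke Math. J.}, 37:103--112, 1970.

\end{thebibliography}
\end{document}
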